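\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Sharp phase transition for random loop models\\ on high-dimensional lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the random loop model with crosses and double bars on the nearest-neighbour lattice $\Z^d$. For all large $d$ and every proportion of crosses, we prove that there is a single critical parameter: the diameter of a loop has exponential tails below it, all loops are finite at it, and infinite loops exist at every larger parameter. We also show that three critical exponents take their mean-field values. In particular, the interchange process on $\Z^d$ has a unique critical time in high dimensions, as conjectured by T\'oth.
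\end{abstract}

\section{Introduction}

Attach a copy of the circle $\T_\beta=\mathbb R/\beta\Z$ to every vertex of a graph, and let every edge carry an independent Poisson process of rate $1$ on $\T_\beta$. The points of these processes are called \emph{links}. Each link is a \emph{cross} with probability $u$ and a \emph{double bar} otherwise. A particle moves along the circles and jumps across every link that it meets, keeping its direction at a cross and reversing it at a double bar. Its trajectories are the \emph{loops}. For $u=1$ they encode the cycles at time $\beta$ of the interchange process, or random stirring process, of Harris \cite{Har}.

The basic question is for which $\beta$ there are infinite loops. T\'oth \cite{Tot} conjectured that for the interchange process on $\Z^d$, $d\ge3$, this happens for all $\beta$ above a critical time. There are two assertions here: infinite loops appear, and once they have appeared they persist. In percolation the second is automatic. For loops it is a serious problem, because an additional link may cut a loop in two.

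Both assertions have been proved in mean-field geometries. For the complete graph we refer to \cite{Sch,BKLM}. On regular trees, Angel \cite{Ang} and Hammond \cite{Ham13} found infinite loops. Hammond \cite{Ham15} proved that the transition is unique when the degree is large, and Hammond and Hegde \cite{HH} extended this to all $u$. Bj\"ornberg and Ueltschi \cite{BU} located the transition to second order in the inverse degree. Betz, Ehlert, Lees and Roth \cite{BELR} obtained a full asymptotic expansion, and local sharpness as soon as every vertex has three children.

On $\Z^d$, Elboim and Sly \cite{ES} proved that the interchange process has infinite cycles for $d\ge5$ and large $\beta$, and Klippel \cite{Kli} recently extended this to $d\ge3$. In the other direction, loops remain finite slightly beyond the percolation threshold of the links \cite{Muh,BKK}. These results leave out an intermediate range of $\beta$, which contains the transition. Uniqueness of the transition is stated as an open problem in \cite[Section 1.2.3]{ES}, where the case of large $d$ is singled out.

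We solve this problem for large $d$ and all $u\in[0,1]$. Theorem \ref{thrm:sharp} shows that the parameters with infinite loops form an open half-line. Theorem \ref{thrm:exponents} describes the behaviour at and near its endpoint.

Our starting point is the renewal structure of \cite{Ang,BELR}. On a tree, cutting a loop at the edges with a single link leaves small clusters that are glued together independently. On $\Z^d$ we cut a loop at those links that disconnect its own trace, and we call the pieces \emph{blobs}. In a suitable description, blobs interact only by excluding each other, as in the analysis of lattice animals by Hara and Slade \cite{HS}. If blobs are small, then merging of loops outweighs splitting. This is the comparison that Hammond \cite{Ham15} made on trees, and we carry it out with a ghost field as in \cite{AB,BA}.

The main task is therefore to prove that blobs are small. Comparison with percolation is of no use, since the links already percolate at the critical point, and there is no BK inequality. We introduce two tools. The first is a resampling argument which shows that rare patterns along a loop are independent up to polynomial factors (Lemma \ref{lem:resampling}). The second is deterministic (Lemma \ref{lem:cutting}). It implies that a large blob typically contains either a long thin cycle or many separate blobs of a smaller scale. Together they give a recursion over scales, provided that long thin cycles are unlikely. That in turn follows from the smallness of blobs, and we close the circle by a continuity argument of the kind used with the lace expansion \cite{Sla}. In place of an expansion we use a pair of differential inequalities, in the spirit of \cite{BFF,DMPS}.

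The dimension that our proof requires is very large, and we have not computed it. Uniqueness of the transition in low dimensions remains open.

When configurations are weighted by $2^{\#\text{loops}}$, the model represents the quantum Heisenberg and XY models \cite{Tot,AN94,Uel}. Low-temperature order for the ferromagnet was recently proved in the preprint \cite{OAI}, on which \cite{Kli} builds. Our arguments use the independence of the links, and we treat only the unweighted model.

Section \ref{sec:results} contains the precise statements. In Section \ref{sec:blobs} we define blobs and prove the resampling lemma, and Section \ref{sec:comb} contains the deterministic part. We bound the size of blobs in Section \ref{sec:size} under a hypothesis which is removed in Section \ref{sec:bootstrap}. Both theorems are proved in Section \ref{sec:ode}.

\section{Main results}\label{sec:results}

Let $\beta>0$ and $u\in[0,1]$. Every nearest-neighbour edge of $\Z^d$ carries a Poisson process of crosses with rate $u$ and one of double bars with rate $1-u$ on $\T_\beta$, all independent. A link on $\{x,y\}$ at time $t$ has the two \emph{ends} $(x,t)$ and $(y,t)$. A trajectory moves at unit speed along a circle $\{x\}\times\T_\beta$. On reaching an end of a link it jumps to the other end, and it reverses its direction if the link is a double bar. Following a trajectory in both directions gives a loop, which is either closed or infinite.

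Let $\gamma$ be the loop through $o=(0,0)$. We write $|\gamma|$ for the number of sites that it visits and $\Lambda$ for its length divided by the length of one circle. For $u=1$, $\Lambda$ is the size of the cycle of the origin in the interchange process. Put $\theta(\beta)=\P_\beta(|\gamma|=\infty)$.

\begin{thrm}[Sharpness of the phase transition]\label{thrm:sharp}
There is $d_0$ such that for all $d\ge d_0$ and $u\in[0,1]$ there exists $\beta_c\in(0,\infty)$ with the following properties.
\begin{enumerate}[label=\textnormal{(\textit{\roman*})}]
\item For $\beta<\beta_c$, the probability that $\gamma$ reaches distance $R$ decays exponentially in $R$.
\item For $\beta=\beta_c$, all loops are finite almost surely.
\item For every $\beta>\beta_c$, we have $\theta(\beta)>0$, and infinite loops exist almost surely.
\end{enumerate}
Moreover, $2d\beta_c\to1$ as $d\to\infty$, uniformly in $u$.
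\end{thrm}

In the next statement, $\asymp$ means that the ratio of the two sides lies between two positive absolute constants.

\begin{thrm}[Critical exponents]\label{thrm:exponents}
For $d\ge d_0$ and $u\in[0,1]$,
\begin{align*}
\E_\beta|\gamma|&\asymp(1-\beta/\beta_c)^{-1} &&\text{for }\beta<\beta_c,\\
\P_{\beta_c}(|\gamma|\ge n)&\asymp n^{-1/2} &&\text{for }n\ge1,\\
\theta(\beta)&\asymp\min\{\beta/\beta_c-1,\,1\} &&\text{for }\beta>\beta_c.
\end{align*}
The same holds with $\Lambda$ in place of $|\gamma|$.
\end{thrm}

We use no earlier result on loop models. Our only external tools are two standard facts about Poisson processes \cite{LP}. The Mecke formula computes the expectation of a sum over tuples of points by inserting these points and integrating over their positions. The Margulis--Russo formula says that the derivative of a probability with respect to the intensity is the integral of the change caused by inserting one point.

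\section{The blob decomposition}\label{sec:blobs}

We stretch time by the factor $2d$. Thus the circles have length $b=2d\beta$, and links have rate $1/(2d)$ on each edge. Unless stated otherwise, $b\ge\frac12$ and $d$ is large. We also fix a killing rate $h\in(0,1]$.

Constants $c,C>0$ do not depend on $d,u,b,h$, and $o(1)$ tends to zero as $d\to\infty$, uniformly in $u,b,h$. The letter $\kappa$ denotes an absolute exponent. It may grow from line to line but, unlike $C$, it does not depend on the integers $J$ and $a$ introduced below.

\subsection{Systems of strands}

On every edge we add an independent Poisson process of \emph{phantoms} with rate $1/(2d)$. Phantoms have no effect on the loops. They play the role of the suppressed jumps of the cyclic time random walk \cite{Ang,ES}. Links and phantoms are together called \emph{rungs}. A \emph{passage} is the crossing of a link by a loop, or the visit of a loop to an end of a phantom. Every rung has exactly two passages.

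An \emph{arc} is an oriented compact piece of a loop. It begins and ends either with a passage or at an ordinary point, which we then call a \emph{free end}. A \emph{strand} is an arc or an entire closed loop. A \emph{system} $S$ is a finite family of strands that share no ordinary point and no passage. We use the following terms.
\begin{itemize}
\item The \emph{nodes} of $S$ are the links that it passes at least once and the phantoms that it passes twice.
\item $\ell(S)$ is the total length of $S$. Its \emph{size} $s(S)$ is $\ell(S)$ plus the number of its passages through nodes.
\item The \emph{graph} $\Gamma(S)$ consists of the closed vertical intervals covered by $S$, together with one edge for each node, joining its two ends.
\item $S$ is \emph{connected} if $\Gamma(S)$ is. A \emph{web} is a connected system with at most three strands.
\item A \emph{bridge} is a link of $S$ that lies on no cycle of $\Gamma(S)$. The \emph{blobs} are the components that remain when all bridges are deleted. If $S$ is connected, its blobs and bridges form a tree.
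\item The \emph{order} of a blob is the number of ends of links of $S$ that it contains, including ends of bridges.
\end{itemize}
A \emph{subsystem} of $S$ is formed from pieces of its strands. We always trim the arcs of a subsystem so that they begin and end with passages through its own nodes. This only removes dangling vertical intervals. Systems are \emph{separated} if their graphs are disjoint and no phantom joins two of them.

We now define a measure on systems all of whose arc ends are free or are passages through nodes. Sum over the systems present in the configuration, integrating over free ends with respect to length. Give each the weight $e^{-h\ell(S)}$, and take the expectation.

A given $S$ is present if and only if its nodes are present, no other link has an end on $S$, and no other phantom has both ends on $S$. We call the positions excluded in this way the \emph{forbidden region} of $S$. Let $m$ be the measure of the set of pairs (edge, time) with both ends on $S$. The forbidden region has total intensity $(2d\ell(S)-m)/(2d)+m/(2d)=\ell(S)$. By the Mecke formula, our measure has the density
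\begin{equation}\label{eq:density}
e^{-(1+h)\ell(S)}\prod_{\text{nodes}}\frac{w\,\mathrm dt}{2d}\prod_{\text{free ends}}\mathrm dt ,
\end{equation}
where $w$ is $u$ for a cross, $1-u$ for a double bar and $1$ for a phantom. Given $S$, the remaining rungs form a Poisson process outside the forbidden region.

For a translation invariant function or class $F$ of systems, $\la F\ra$ denotes its \emph{intensity}, that is, its integral per unit volume of $\Z^d\times\T_b$. For instance, $\E[F(\gamma)e^{-h\ell(\gamma)}]=\la\ell F\ra$ if $F$ is a function of a closed loop.

The purpose of the phantoms is that \eqref{eq:density} is multiplicative. We use this in three ways.
\begin{enumerate}[label=(R\arabic*)]
\item The density of a union of separated systems is the product of their densities.
\item A \emph{cut link} is a bridge that is passed exactly once. Deleting it leaves two systems, each with a new free end. The measure factorises, with one simple random walk step between the two parts.
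\item Suppose that a bridge is passed twice by the same strand, neither time at an end of the strand, and that one side of it consists only of the piece between these passages. Deleting the link closes this piece into a loop, which we call a \emph{pendant loop}, and rejoins the rest of the strand. The measure factorises into that of the remaining system, a point on it chosen by length, one random walk step, and a loop with the law of $\gamma$ and the weight $e^{-h\ell(\gamma)}$.
\end{enumerate}
These decompositions give upper bounds. They can be reversed whenever the parts visit no common site, which gives lower bounds.

Let $X$ be the trajectory that starts upwards from $o$, run until time $\ell(\gamma)$. It finds new links towards neighbouring points that it has not visited, and new phantom nodes towards those that it has. Hence the nodes of $X[0,\tau]$ appear at the jump times of a Poisson process $N$ of rate $1$. In particular,
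\begin{equation}\label{eq:poisson}
s(\gamma)\le\ell(\gamma)+2N(\ell(\gamma)),\qquad \Lambda=\ell(\gamma)/b\le|\gamma|\le1+N(\ell(\gamma)).
\end{equation}

\subsection{Counting and resampling}

Call $S$ \emph{$k$-regular} if, on every piece of a strand that passes no link, the length plus the number of passages through nodes of $S$ is at most $k$.

\begin{lem}\label{lem:count}
Let $T\ge2$. Among the systems of size at most $T$, the following intensity bounds hold.
\begin{enumerate}[label=\textnormal{(\textit{\alph*})}]
\item Connected systems with at most seven strands: $CT^\kappa$.
\item Webs with a subsystem in a translation invariant class $\cA$: $CT^\kappa\la\cA\ra$.
\item Webs that are not $k$-regular: $CT^\kappa e^{-ck}$.
\item Webs whose nodes, viewed as a multigraph on $\Z^d$, contain a cycle: $C_T/d$.
\end{enumerate}
\end{lem}

\begin{proof}
Call $S$ \emph{tame} if its length plus the number of all its passages is at most $3T$. Given $S$, the number of its passages through phantoms that are not nodes is Poisson with mean at most $T$. So $S$ is tame with probability at least $\frac12$, and it suffices to count tame systems.

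In any configuration, the tame connected systems with at most seven strands that contain a given point or passage have total measure at most $CT^\kappa$. Indeed, the choices for the two ends of a strand through a given place have measure at most $CT^2$. In a suitable order, each further strand contains the other passage of a rung that an earlier strand passes. By translation invariance we obtain the following principle. If every system of a class carries at least unit mass of some stationary random measure with intensity $\rho$, then the class has intensity at most $CT^\kappa\rho$.

For (\textit a), apply this to the set of all passages. A connected system without nodes is an interval or a circle, and these have intensity at most $CT$. For (\textit b), place a unit mass on each member of $\cA$. The weight $e^{-h\ell}$ of a web is at most that of its subsystem.

For (\textit c), the web contains an interval of length $k/10$ without link ends, or an interval of length at most $k/10$ with at least $9k/10$ phantom ends. Both patterns have intensity at most $Ce^{-ck}$.

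For (\textit d), the nodes lie in a time window of length $T$ and form a connected multigraph with $j\le T$ edges and at most $j$ vertices. There are at most $C_T(2d)^{j-1}$ such multigraphs containing the origin, and each edge contributes a factor at most $CT/d$.
\end{proof}

The next lemma is our substitute for the BK inequality. A union bound over the positions of $J$ patterns would cost about $T^{dJ}$. The point is to obtain an exponent that does not depend on $d$.

\begin{lem}[Resampling]\label{lem:resampling}
Let $\cA$ be a translation invariant class of webs, and let $J\in\mathbb N$. The webs of size at most $T$ that have $J$ mutually separated subsystems in $\cA$ have intensity at most $C(T^\kappa\la\cA\ra)^J$.
\end{lem}

\begin{proof}
For a separated tuple $A=(A_1,\dots,A_J)$, let $E_A$ be the event that $A$ is contained in a tame web $S$ of size at most $T$. As in the previous proof, and by (R1), the intensity is at most $CT^\kappa$ times the integral of $\P(E_A\mid A)$ against the product measure on $\cA^J$, modulo simultaneous translations.

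Given $A$, delete its nodes and fill its forbidden region with independent Poisson rungs. \emph{The new configuration $\omega'$ has the unconditioned law, whatever $A$ is.} The number of added rungs is Poisson with mean $\ell(A)\le T$. At the cost of a factor $2$ we assume that it is at most $2T$.

The \emph{ports} of $A_i$ are the ends of its links, the ends of its arcs, and both ends of every rung of $\omega'$ that has an end on $A_i$. On $E_A$ there are at most $CT$ ports. For a point $p$, let $R(p)$ be the set of points that can be reached from $p$ along at most four pieces of loops of $\omega'$. Here each piece has length plus number of passages at most $3T$, and one changes from a piece to the next at the two passages of a common rung. The set $R(p)$ depends only on $p$ and $\omega'$. Its length and its number of rung ends are at most $CT^4$.

Join $i$ to $j$ if $R(p)$ contains a port of $A_j$ for some port $p$ of $A_i$. We claim that on $E_A$ this graph on $\{1,\dots,J\}$ is connected. Cut $S\setminus A$ at all ports. The resulting pieces meet no deleted or added rung in their interior, so they are pieces of loops of $\omega'$. Each piece ends at a port or is an entire strand of $S$. Now split the indices into two nonempty classes with no port in common. Since $\Gamma(S)$ is connected, there is a chain of pieces, consecutive ones sharing a rung, from a piece ending at a port of the first class to a piece ending at a port of the second. In a shortest such chain the inner pieces end at no port. They are therefore entire strands of $S$ disjoint from $A$, and there are at most two of them. This proves the claim.

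Fix $\omega'$, the shapes of all $A_i$ up to translation, the position of $A_1$, and a spanning tree on $\{1,\dots,J\}$. Suppose that $A_i$ has been placed and has at most $CT$ ports, and let $R$ be the union of the sets $R(p)$ over these ports. A child $A_j$ must be placed in one of two ways. Either one of its at most $CT$ link ends and arc ends lies in $R$, or it covers an end of a rung of $\omega'$ that touches $R$. In both cases the admissible translations have measure at most $CT^6$. Integrating over positions along the tree, and then over shapes, gives $J^J(CT^6)^{J-1}\la\cA\ra^J$.
\end{proof}

\section{Combinatorics of large blobs}\label{sec:comb}

This section is deterministic. For $k\ge3$, a \emph{$k$-necklace} of a connected system is a set of $k$ links whose deletion leaves exactly $k$ components, joined cyclically by these links. A necklace lies in a single blob, and it contains necklaces of all smaller lengths.

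\begin{lem}\label{lem:growth}
If a web has a blob of order at least $k$, then some subweb has a $k$-necklace or a blob whose order lies in $[k,k^2]$.
\end{lem}

\begin{proof}
Build the strands one after another, advancing from one node passage to the next, and stop when some blob first has order at least $k$. A step that adds a new link raises orders by at most one. A step that joins two components merges two blobs. A step that closes a cycle through $j$ bridges merges $j+1$ blobs. If $j\ge k$, these bridges contain a $k$-necklace. In all other cases the new order is at most $k^2$. Take the component in which the last step occurred.
\end{proof}

The next lemma says that, in the absence of necklaces, a large blob is visible in three pieces however the strands are cut up.

\begin{lem}\label{lem:cutting}
Let $S$ be a connected system with at most $P$ strands and with a blob $B$ of order at least $n$. Let $I_1,I_2,\dots$ be at most $P$ disjoint strands contained in $S$, which together contain all but at most $P$ of its node passages. If $n\ge C(Pk)^5$, then $S$ has a $k$-necklace, or some union of at most three of the $I_j$ is connected and has a blob of order at least $k$.
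\end{lem}

\begin{proof}
Suppose that both conclusions fail. Call a link of $S$ \emph{loose} if it lies on no cycle of any $\Gamma(I_i\cup I_j)$.

\emph{Step 1: $B$ contains at most $CP^2k$ loose links.}
In the cycle space of $\Gamma(S)$ over $\mathbb F_2$, the cycles of the graphs $\Gamma(I_i\cup I_j)$ span a subspace of codimension at most $CP^2$. To see this, fix one junction, a common point or a phantom, for each pair of pieces whose union is connected. Whenever a closed path in $\Gamma(\bigcup_jI_j)$ changes from $I_i$ to $I_j$, we can reroute it through that junction by adding a closed path in $\Gamma(I_i\cup I_j)$. After that, its class is determined by the parities with which it uses the junctions. Finally, $\Gamma(S)$ arises from $\Gamma(\bigcup_jI_j)$ by adding at most $CP$ rungs and vertical intervals.

Contract everything in $B$ except the loose links. The result is a two-edge-connected multigraph of cycle rank $r\le CP^2$. It is a cycle or a subdivision of a multigraph with at most $3r$ edges. If it had more than $3rk$ edges, then $k$ of them would be in series and would form a necklace.

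\emph{Step 2: a large subtree in one piece.}
Some piece $I$ has at least $cn/P$ ends of its links in $B$. The graph $\Gamma(I)\cap B$ is connected, because a simple path between two points of $B$ uses no bridge of $S$. Delete the loose links from it. One of the resulting components contains at least $cn/(P^3k)$ ends of links of $I$. All blobs of $I$ have order less than $k$. So the bridges of $I$ in this component form a subtree $\mathcal T$ of the tree of $I$, with at least $cn/(P^3k^2)$ edges, none of which is loose.

\emph{Step 3: two further pieces.}
Let $U$ be a connected union of pieces and $I_j$ another piece. Let $H_j(U)$ be the set of bridges of $U$ that are passed by $I_j$ or lie on a cycle of $\Gamma(U\cup I_j)$. This is the edge set of a subtree of the tree of $U$, namely of the subtree spanned by the blobs that $I_j$ meets or is joined to by a phantom.

Every edge of $\mathcal T$ belongs to some $H_j(I)$, since it is not loose. Hence for some $j$ the subtree $\mathcal T\cap H_j(I)$ has at least $cn/(P^4k^2)$ edges. Together with the adjacent blobs of $I$, it forms a connected subgraph of $\Gamma(U)$, where $U=I\cup I_j$. The blobs of $U$ have order less than $k$. So the bridges of $U$ in this subgraph form a subtree $\mathcal T'$ of the tree of $U$, with at least $cn/(P^4k^3)$ edges.

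Each edge of $\mathcal T'$ belongs to $H_j(I)$ and lies on no cycle of $\Gamma(U)$. It is therefore passed by both $I$ and $I_j$, and so by no other piece. Since it is not loose, it belongs to some $H_l(U)$. For some $l$, the subtree $\mathcal T'\cap H_l(U)$ has at least $cn/(P^5k^3)\ge k$ edges. These edges are not passed by $I_l$, so they all lie on cycles of $\Gamma(U\cup I_l)$. As they form a subtree, they lie in a single blob of $U\cup I_l$. This is a contradiction.
\end{proof}

\section{The size of blobs}\label{sec:size}

Let $D$ be the step distribution of simple random walk on $\Z^d$. For $z\in[0,1]$ put
\[
G_z(x)=\E\int_0^{\ell(\gamma)}e^{-h\tau}\,z^{\#\{\text{cut links of }X[0,\tau]\}}\,\mathbf 1\{X_\tau\text{ is at site }x\}\,\mathrm d\tau ,
\]
and set $\sigma_z=\sum_xG_z(x)\le1/h$. We write $Q_z=G_z*D$, $Q=Q_1$ and $Q^+=\delta_0+Q$. Let $\tau_x$ be the first time at which $X$ visits the site $x$. Applying (R2) to the link through which it does so gives
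\begin{equation}\label{eq:hit}
\E[e^{-h\ell(\gamma)};\ \gamma\text{ visits }x]\le\E e^{-h\tau_x}\le Q^+(x).
\end{equation}
Hats denote Fourier transforms, which we integrate against the uniform probability measure on $[-\pi,\pi]^d$. Throughout this section we assume
\begin{equation}\label{eq:H}
\int\hat Q^{2a}\le1,\qquad\E[e^{-h\ell(\gamma)};\ \ell(\gamma)\ge L]\le e^{20}L^{-1/2}\quad\text{for all }L\ge1.\tag{H}
\end{equation}
Here $a\ge4$ is an absolute integer, chosen in the proof of Proposition \ref{prop:tail}. By \eqref{eq:poisson}, the second condition implies
\begin{equation}\label{eq:sizetail}
\E[e^{-h\ell(\gamma)};\ s(\gamma)\ge L]\le CL^{-1/2}.
\end{equation}

\begin{lem}\label{lem:necklace}
The webs of size at most $T$ with a $k$-necklace have intensity at most $CT^\kappa k^{-a}$.
\end{lem}

\begin{proof}
Let $p$ be a point at the site $x$. Let $g_m(p)$ be the expectation of $e^{-h\tau}$ on the event that $X$ reaches $p$ at a time $\tau$ and $X[0,\tau]$ has at least $m$ cut links. Selecting $a$ of these, and using (R2), \eqref{eq:hit} and \eqref{eq:H}, we find
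\begin{equation}\label{eq:depth}
\binom ma g_m(p)\le(Q^{*a}*Q^+)(x)\le\int|\hat Q|^a(1+|\hat Q|)\le2 .
\end{equation}

We may assume that $k$ is large. Let $e_1,\dots,e_k$ be a necklace of a web $S$, in cyclic order, and put $m=\lfloor k/4\rfloor$. One strand passes at least $k/3$ of these links. It therefore contains a piece $\alpha$ that runs between some $e_i$ and $e_{i+m+1}$ and stays in the part of $\Gamma(S)$ between them. The $m$ necklace links in this part are cut links of $\alpha$.

Let $S'$ be what remains of $S$ when this part is removed, keeping the passages through $e_i$ and $e_{i+m+1}$. Then $S'$ is connected and has at most seven strands. It meets $\alpha$ only at the two ends of $\alpha$, for which there are at most $CT^2$ choices. By \eqref{eq:density}, Lemma \ref{lem:count}(\textit a) and \eqref{eq:depth}, the systems of the form $S'\cup\alpha$ have intensity at most $CT^\kappa\sup_pg_m(p)\le CT^\kappa k^{-a}$. Now apply Lemma \ref{lem:count}(\textit b).
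\end{proof}

A \emph{$k$-witness} is a web of size at most $k^{50}$ with a blob of order at least $k$. Let $v(k)$ be the intensity of $k$-witnesses.

\begin{prop}\label{prop:tail}
There is an absolute choice of $a$ such that, for large $d$, \eqref{eq:H} implies $v(n)\le Cn^{-100}$ for all $n$.
\end{prop}

\begin{proof}
Let $n$ be large, and put $k=\lfloor n^{1/300}\rfloor$, $T=n^{50}$ and $J=1200$. Call an $n$-witness \emph{exceptional} if one of the following holds:
\begin{enumerate}[label=(\arabic*)]
\item it is not $k$-regular;
\item some subweb has a $k$-necklace;
\item some subweb has a blob of length at most $k^{14}$ carrying at least $a$ pendant loops of size at least $k^{30}$.
\end{enumerate}
By (R3), \eqref{eq:sizetail} and Lemma \ref{lem:count}(\textit a), the subwebs in (3) have intensity at most $CT^\kappa(k^{14}k^{-15})^a$. With Lemmas \ref{lem:count} and \ref{lem:necklace}, it follows that exceptional witnesses have intensity at most $CT^\kappa k^{-a}$.

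\emph{Step 1: every other $n$-witness $S$ contains $J$ separated $k$-witnesses.}
Suppose that we have found fewer than $J$. Let $Z$ be the set of passages of $S$ through those of its nodes that are passed by one of them. By regularity, $|Z|\le Ck^{51}$. Remove $Z$ from $S$, and shorten the remaining pieces so that their ends are node passages of $S$. This leaves at most $Ck^{51}$ strands, which contain all other node passages and are separated from the witnesses found so far. Since $n\ge C(k^{51}k^6)^5$, Lemma \ref{lem:cutting} gives a web formed from these strands with a blob of order at least $k^6$. By Lemma \ref{lem:growth}, it has a subweb $S_1$ with a blob $B$ whose order lies in $[k^6,k^{12}]$.

It remains to reduce the size. Discard the strands of $S_1$ that miss $B$. Shorten each other arc to the part between its first and its last passage through a node with an end in $B$. This does not change $B$ or its order. By regularity, the part of $S_1$ in $B$ has size at most $k^{14}$. The rest now consists of at most $k^{12}$ excursions, each of which leaves $B$ through a bridge and returns through the same bridge. At most six of these bridges are passed at the end of an arc, and the other excursions are pendant loops. Since (3) fails, fewer than $a+6$ excursions have size at least $k^{30}$.

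Remove these long excursions, keeping the passages through their bridges. We obtain a connected system of size at most $k^{50}$, with at most $a+9$ strands, in which $B$ still has order at least $k^6$. A necklace of this system would be a necklace of $S_1$. Lemma \ref{lem:cutting}, applied with $P=a+9$ to its own strands, therefore yields a further $k$-witness.

\emph{Step 2: the recursion.}
We have $T\le Ck^{15000}$. By Step 1 and Lemma \ref{lem:resampling}, there is an integer $\kappa_0\ge50$, independent of $a$, with
\[
v(n)\le C\big(k^{\kappa_0}v(k)\big)^J+Ck^{\kappa_0-a}.
\]
Put $q=2\kappa_0$ and $a=\kappa_0+600q$. If $v(k)\le k^{-q}$, then $v(n)\le Ck^{-600q}\le n^{-q}$, provided that $k\ge k_0$ for a large absolute constant $k_0$.

\emph{Step 3: the initial scales.}
It remains to prove that $v(k)\le k^{-q}$ for $k_0\le k\le k_0^{300}$. The $k$-witnesses covered by Lemma \ref{lem:count}(\textit d) contribute at most $C_k/d$. In any other $k$-witness, all links are bridges and at most two nodes are phantoms. Its blob of order at least $k$ therefore occupies at most three sites and has degree at least $k$ in the tree of blobs.

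If $b\le\sqrt k$, we use that some site carries at least $k/3$ link ends. This pattern has intensity at most $Ce^{-ck}$. If $b>\sqrt k$, we use that the tree has at least $k$ leaves. One of them contains neither a phantom nor the end of an arc, so it is an entire circle with a single link end. The witness is then not $\sqrt k$-regular. By Lemma \ref{lem:count} and its proof, in both cases
\[
v(k)\le C_k/d+Ck^{50\kappa}e^{-c\sqrt k}.
\]
Choose first $k_0$ and then $d$ large.
\end{proof}

We now remove the restriction on the total size. A \emph{flower} is a web together with one of its blobs $B$, such that a pendant loop hangs from every bridge leaving $B$. Let $|B|$ be one plus the length of $B$ plus the number of ends of nodes in $B$. Call $B$ \emph{cyclic} if it contains a cycle that uses a rung.

\begin{prop}\label{prop:flower}
Under \eqref{eq:H}, the intensities over all flowers satisfy
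\[
\big\la|B|^3\big\ra\le C,\qquad\big\la|B|^3;\ B\text{ cyclic}\big\ra=o(1).
\]
\end{prop}

\begin{proof}
Consider the flowers with $n\le|B|<2n$. Remove all pendant loops of size at least $n^3$ from $B$, and let $j$ be their number. This leaves a flower of size at most $Cn^4$ whose blob $B'$ satisfies $|B'|=|B|-j$. By (R3) and \eqref{eq:sizetail}, the removed loops contribute a factor at most $(Cn^{-1/2})^j/j!$.

By Lemma \ref{lem:count}(\textit a), the terms with $j\ge n/2$ sum to at most $Ce^{-n}$. If $j<n/2$, put $m=\lfloor\sqrt n/4\rfloor$. In an $m$-regular web, a blob of order less than $m$ satisfies $|B'|\le1+m+(2m+3)m<n/2$ for large $n$. So the remaining web is an $m$-witness or is not $m$-regular. There are at most $Cn^4$ choices for its distinguished blob. By Proposition \ref{prop:tail} and Lemma \ref{lem:count}(\textit c), the total intensity is at most $Cn^{-40}$.

For fixed $n$, the same removal and Lemma \ref{lem:count}(\textit a),(\textit d) bound the intensity by $C_n$, and that of the cyclic flowers by $C_n/d$. Summing over dyadic $n$ proves both claims.
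\end{proof}

\section{Closing the bootstrap}\label{sec:bootstrap}

We show that \eqref{eq:H} implies a stronger form of itself. From now on we abbreviate $\ell=\ell(\gamma)$ and put
\[
f=\E e^{-h\ell},\qquad\chi=\E[\ell e^{-h\ell}],\qquad M=1-f=h\sigma_1 ,
\]
where infinite loops contribute zero to $f$ and $\chi$. We begin with analogues of the tree graph inequalities of \cite{AN84}.

\begin{lem}\label{lem:overlap}
Assume \eqref{eq:H}. Then $c\le\sigma_0\le C$ and $\E[\ell^2e^{-h\ell}]\le C(1+\chi)^3$. Moreover, there is a symmetric function $W\ge0$ on $\Z^d$ with the following properties.
\begin{enumerate}[label=\textnormal{(\textit{\alph*})}]
\item The arcs that visit $x$ contribute at most $\sigma_zW(x)$ to $\sigma_z$.
\item $\E[\ell e^{-h\ell};\ \gamma\text{ visits }x]\le(1+\chi)W(x)$.
\item $D*W$ and $D*W*W$ are $o(1)$, uniformly on $\Z^d$.
\end{enumerate}
\end{lem}

\begin{proof}
An arc with free ends and no cut link is a flower, where $B$ is the blob containing both ends. Hence $\sigma_0\le C$. Arcs of length at most $\frac12$ without links give $\sigma_0\ge c$.

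Such a flower visits $x$ either in $B$ or in a pendant loop. By (R3), \eqref{eq:hit} and Proposition \ref{prop:flower}, those that start at $o$ and visit $x$ have weight at most $(\nu*Q^+)(x)$, where $\nu\ge0$ has total mass at most $C\la|B|\ra\le C$. Now split a general arc at its cut links, and choose a part that visits $x$. By (R2), what precedes this part contributes a convolution with $Q^+$, and what follows it contributes $1+\sigma_z\le C\sigma_z$. This proves (\textit a) for a function of the form
\[
W=\nu*Q^+*Q^+,\qquad\sum_x\nu(x)\le C .
\]

The left side of (\textit b) is the intensity of loops with two chosen points that visit the site at displacement $x$ from the first point. Choose a third point at that site, and let $B$ be the median of the three points in the tree of blobs. Each point lies in $B$ or in its own pendant loop at $B$. Removing these pendant loops leaves a flower. The second point contributes at most $|B|(1+\chi)$. The first and the third each contribute a position on or next to $B$, of total mass at most $2|B|$, and a convolution with $Q^+$. This proves (\textit b) after enlarging and symmetrising $\nu$. The same decomposition with three unconstrained points gives $\E[\ell^2e^{-h\ell}]\le\la|B|^3\ra(1+\chi)^3$.

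Finally, $\int\hat D^2=1/(2d)$. So \eqref{eq:H} and the Cauchy--Schwarz inequality bound both functions in (\textit c) by $C\int|\hat D|(1+|\hat Q|)^4\le Cd^{-1/2}$.
\end{proof}

\begin{lem}\label{lem:fourier}
Under \eqref{eq:H}, we have $\int\hat Q^{2a}=o(1)$.
\end{lem}

\begin{proof}
The derivative $\partial_zG_z$ counts arcs with a chosen cut link. By (R2), $\partial_zG_z\le G_z*D*G_z$, and the difference comes only from pairs of arcs that visit a common site. Apply Lemma \ref{lem:overlap}(\textit a) to the second arc and to the reversal of the first. This gives
\begin{equation}\label{eq:dz}
0\le Q_z*Q_z-\partial_zQ_z,\qquad\sum_x(Q_z*Q_z-\partial_zQ_z)(x)\le\sigma_z^2\,(D*W*W)(0)=o(1)\,\sigma_z^2 .
\end{equation}
Change the variable from $z$ to $t=\log(\sigma_z/\sigma_0)$, so that $\mathrm dt/\mathrm dz=(1+o(1))\sigma_z$. Put $\rho_t=\hat Q_z/\sigma_z$. Then $|\rho_t|\le|\hat D|$, and \eqref{eq:dz} gives
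\begin{equation}\label{eq:rho}
\partial_t\rho_t(\zeta)=\rho_t(\zeta)^2-\rho_t(\zeta)+o(1),
\end{equation}
uniformly in $t$ and $\zeta$.

Let $j=2a+2$ and $\varepsilon=1/(2j)$. We claim that the set $\Omega_t=\{\zeta:|\rho_t(\zeta)|>\varepsilon\}$ has measure at most $e^{-cd(1+t)}$. Since $\rho_t^2$ is the Fourier transform of a symmetric probability measure,
\[
1-\rho_t(2\zeta)^2\le4\big(1-\rho_t(\zeta)^2\big).
\]
Thus $|\rho_t(2\zeta)|\le\varepsilon$ implies $\rho_t(\zeta)^2\le\frac{13}{16}$. By \eqref{eq:rho}, there is a constant $t_0$ such that then $|\rho_{t'}(\zeta)|\le\varepsilon$ for all $t'\ge t+t_0$. By iteration, every $\zeta\in\Omega_t$ satisfies $|\hat D(2^i\zeta)|>\varepsilon$ for $0\le i<m$, where $m=1+\lfloor t/t_0\rfloor$. Hence, for some choice of $m$ signs $s_i$,
\[
\sum_{l=1}^d\sum_{i<m}s_i\cos(2^i\zeta_l)>\varepsilon dm .
\]
We have $e^{\varepsilon y}\le\cosh\varepsilon+y\sinh\varepsilon$ for $|y|\le1$, and each product $\prod_i(1+c_i\cos(2^i\zeta_l))$ has mean $1$. So the exponential Markov inequality bounds the measure of $\Omega_t$ by $2^me^{-\varepsilon^2dm}(\cosh\varepsilon)^{dm}\le(2e^{-\varepsilon^2d/2})^m$. This proves the claim.

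Let $K_i=Q_z^{*i}(0)=\int\hat Q_z^i$. For $1\le i\le j$ we have $K_i=o(1)$ at $t=0$, and \eqref{eq:dz} gives $\partial_tK_i\le2iK_{i+1}/\sigma_z$. Since $j$ is even, splitting the integral $K_{j+1}$ according to $\Omega_t$ yields
\[
\partial_tK_j\le K_j+Ce^{jt}e^{-cd(1+t)} .
\]
Therefore $K_j=o(1)e^t$. Using $\sigma_z\ge ce^t$ twice, we obtain $K_{j-1}=o(1)(1+t)$ and then $K_{j-2}=o(1)$, uniformly in $t$. Take $z=1$.
\end{proof}

\begin{lem}\label{lem:finite}
Assume \eqref{eq:H} for all killing rates in $[h,1]$.
\begin{enumerate}[label=\textnormal{(\textit{\alph*})}]
\item If $b\le10$, then $\chi\ge c$ and $\E[\ell^2e^{-h\ell}]\ge e^{-20}\chi^3$.
\item If $b\ge10$, then $f\le\frac12$ and $\chi\le1$.
\item In both cases, $\E[e^{-h\ell};\ \ell\ge L]\le e^{11}L^{-1/2}$ for all $L\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
(\textit a) A circle without links gives $\chi\ge be^{-2b}$. To such a circle attach three loops, each with a chosen point. Ignoring overlaps, these objects have intensity $b^2e^{-(1+h)b}\chi^3$. By Lemma \ref{lem:overlap}(\textit b),(\textit c), only a fraction $o(1)$ of it comes from objects in which two of the four parts share a site. Each of the other objects is a loop with three chosen points, from which the circle is recovered as their median blob. Loops with three chosen points have intensity $\E[\ell^2e^{-h\ell}]$, and the claim follows.

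(\textit b) Let $B$ be the blob of a closed loop $\gamma$ that contains $o$. It is either cyclic or a single circle. By (R3), the second case has weight at most $e^{-(1+h)b}\sum_j(bf)^j/j!$. Proposition \ref{prop:flower} thus gives
\[
f\le e^{-b(1+h-f)}+o(1),\qquad\E[\ell(B)e^{-h\ell}]\le be^{-b(1+h-f)}+o(1).
\]
The first inequality shows that $f<\frac12$ at killing rate $1$, and that $f\ne\frac12$ at every rate in $[h,1]$. By continuity, $f<\frac12$. The second inequality then gives $\E[\ell(B)e^{-h\ell}]\le\frac12$. A point of $\gamma$ lies in $B$ or in a pendant loop, so $\chi\le\frac12(1+\chi)$.

(\textit c) For $b\ge10$ this is Markov's inequality. For $b\le10$, regard $\chi$ as a function of the killing rate. Part (\textit a) says that $(\chi^{-2})'\ge2e^{-20}$ on $[h,1]$. So $\chi(h+x)\le e^{10}(2x)^{-1/2}$ as long as $h+x\le1$, and $\chi\le1$ at larger rates. Now use
\[
(1-e^{-1})\,\E[e^{-h\ell};\ \ell\ge L]\le\int_0^{1/L}\chi(h+x)\,\mathrm dx .\qedhere
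\]
\end{proof}

\begin{prop}\label{prop:H}
For large $d$, \eqref{eq:H} holds for all $u\in[0,1]$, $b\ge\frac12$ and $h\in(0,1]$.
\end{prop}

\begin{proof}
It holds at $h=1$, where $|\hat Q|\le1$. The quantities $\int\hat Q^{2a}$ and $\sup_{L\ge1}L^{1/2}\E[e^{-h\ell};\ell\ge L]$ are continuous in $h>0$. For the second, this follows from $\sup_{x\ge0}\sqrt x\,|e^{-hx}-e^{-h'x}|\to0$ as $h'\to h$. If \eqref{eq:H} holds on $[h,1]$, then Lemmas \ref{lem:fourier} and \ref{lem:finite}(\textit c) show that both quantities are strictly below their bounds at $h$. So the set of such $h$ is open and closed in $(0,1]$.
\end{proof}

From now on, all estimates of Sections \ref{sec:size} and \ref{sec:bootstrap} hold unconditionally.

\section{Reduction to a differential equation}\label{sec:ode}

Put $\eta=hb$, and regard
\[
M=M(b,\eta)=1-\E_be^{-\eta\Lambda}
\]
as a function of $b$ and $\eta>0$. We also regard $\theta$ as a function of $b$, so that $\theta(b)=M(b,0+)$. Replacing $b$ by $\lambda b$ is equivalent to multiplying the rates of all rungs by $\lambda$. This multiplies \eqref{eq:density} by $\lambda^{\#\text{nodes}}e^{-(\lambda-1)\ell}$. Hence $1-M$ is a Laplace transform in $\log\lambda$ and $\lambda+h$, and it is smooth.

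\begin{prop}\label{prop:burgers}
For $b\in[\frac12,10]$ and $\eta\in(0,\frac12]$,
\begin{equation}\label{eq:burgers}
\partial_bM=(1+o(1))\,M\,\partial_\eta M,\qquad-\partial_\eta^2M\asymp(\partial_\eta M)^3 .
\end{equation}
\end{prop}

\begin{proof}
We have $\partial_\eta M=\chi/b$. The second relation follows from Lemmas \ref{lem:overlap} and \ref{lem:finite}(\textit a).

For the first, place independent Poisson \emph{marks} with rate $h$ on the circles, so that $M$ is the probability that $\gamma$ is marked. By the Margulis--Russo formula,
\[
b\,\partial_bM=\Sigma_+-\Sigma_- .
\]
Here $\Sigma_+$ is the expected intensity of the links whose insertion makes $\gamma$ marked, and $\Sigma_-$ that of the links whose insertion makes it unmarked. To justify the formula in infinite volume, first delete all links outside a box. Whether a link counts is decided by the maximal arcs without marks through $o$ and through its ends. One of its ends must lie on the first of these arcs, whose length is dominated by a sum of two exponential variables. So we may pass to the limit.

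An inserted link makes $\gamma$ marked exactly if it joins the unmarked loop $\gamma$ to a marked loop. Let $o'$ be a uniformly chosen neighbour of $o$ at time $0$. By translation invariance,
\[
\Sigma_+=\E[\ell(\gamma);\ \gamma\text{ is unmarked and the loop through }o'\text{ is marked}].
\]
We encode this by the loop $\gamma$ with a chosen point, and by the arc that runs upwards from $o'$ to its first mark. The end at the mark is a free end with an extra factor $h$. By (R1), separated pairs contribute at most $\chi h\sigma_1=\chi M$. By Lemma \ref{lem:overlap}, they contribute at least
\[
\chi M-(1+\chi)M\,(D*W*W)(0)=(1-o(1))\chi M .
\]

An inserted link makes $\gamma$ unmarked only if it splits off an unmarked arc through $o$ from a marked loop. By translation invariance,
\[
\Sigma_-\le C\,\E[\tau;\ X\text{ reaches }o'\text{ at a time }\tau\text{ and meets its first mark later}].
\]
We encode this by the arc of $X$ up to the first mark, with a point chosen before time $\tau$.

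It remains to bound $\Sigma_-$ and the contribution to $\Sigma_+$ of pairs that are not separated. In both cases, add a phantom joining $o$ and $o'$. By \eqref{eq:density}, this turns the expectation into an intensity of webs. The new phantom lies on a cycle, so its blob $B$ is cyclic. Every strand meets $B$, and the arc starts in $B$. The chosen point lies in $B$ or in a pendant loop at $B$. The end at the mark lies in $B$ or beyond a cut link leaving $B$. Removing this pendant loop and this final part of the arc leaves a flower. By (R2), (R3) and Proposition \ref{prop:flower}, both terms are at most
\[
Ch(1+\sigma_1)(1+\chi)\,\big\la|B|;\ B\text{ cyclic}\big\ra=o(1)\,\chi M ,
\]
where we used $\sigma_1\ge c$ and $\chi\ge c$.
\end{proof}

Before solving \eqref{eq:burgers}, we show that a finite mean implies exponential decay. This is a simpler use of resampling.

\begin{lem}\label{lem:decay}
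Let $b>0$. If $\E\Lambda<\infty$, then the probability $p(R)$ that $X$ reaches graph distance $R$ decays exponentially.
\end{lem}

\begin{proof}
Let $A$ be the arc of $X$ up to its first passage to distance $r$, if it exists. Given $A$, delete its nodes and fill its forbidden region as in Lemma \ref{lem:resampling}, obtaining $\omega'$. All ends of deleted or added links lie within distance $r+1$ of the origin.

Suppose that $X$ goes on to distance $R+r+1$, and consider its last visit to one of these ends before that. From there it covers distance at least $R$ along a trajectory of $\omega'$ that uses no added link. For an end of a link of $A$, this has conditional probability at most $2p(R)$. By the Mecke formula, the ends of added links together contribute at most $4\ell(A)p(R)$. Hence
\[
p(R+r+1)\le C\,\E[s(\gamma);\ X\text{ reaches distance }r]\;p(R).
\]
By \eqref{eq:poisson} and Wald's identity, $\E s(\gamma)\le3\E\ell<\infty$. So the prefactor is less than $1$ for large $r$.
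\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:sharp}]
For $b<1$, the cluster of the origin in the graph of edges that carry a link is dominated by a branching process with mean $b$. Hence $\E\Lambda\le\E|\gamma|\le(1-b)^{-1}$. For $b\ge10$, letting $h\downarrow0$ in Lemma \ref{lem:finite}(\textit b) gives $\theta(b)\ge\frac12$.

Now let $b\in[\frac12,10]$. The second relation in \eqref{eq:burgers} gives $\partial_\eta M\le C\eta^{-1/2}$. So $0\le M(b,\eta)-\theta(b)\le C\sqrt\eta$, and $\theta$ is continuous on this interval. There is an absolute $m_0>0$ with $M(b,\frac12)\ge m_0$. For $0<m<m_0$ put
\[
\eta(b,m)=\inf\{\eta>0:\ M(b,\eta)\ge m\}.
\]
This function is continuous, and it vanishes if and only if $\theta(b)\ge m$. Wherever it is positive, \eqref{eq:burgers} becomes
\begin{equation}\label{eq:inverse}
\partial_b\eta=-(1+o(1))\,m,\qquad\partial_m^2\eta\asymp1 .
\end{equation}
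In particular, once $\eta(\cdot,m)$ has reached zero it stays there. Therefore, for $\frac12\le b<b'\le10$,
\begin{equation}\label{eq:linear}
\eta(b',m)=\big(\eta(b,m)-(1+o(1))\,m\,(b'-b)\big)_+ .
\end{equation}
Let $r(b)=1/\E_b\Lambda=\lim_{m\downarrow0}\eta(b,m)/m$. Dividing \eqref{eq:linear} by $m$ gives
\[
r(b')=\big(r(b)-(1+o(1))(b'-b)\big)_+ .
\]
Since $r(\frac12)>0=r(10)$, there is $b_c\in(\frac12,10]$ with $r(b_c)=0$ and
\begin{equation}\label{eq:gamma}
\E_b\Lambda=\frac{1+o(1)}{b_c-b}\qquad\text{for }\tfrac12\le b<b_c .
\end{equation}

Put $\beta_c=b_c/(2d)$. Lemma \ref{lem:decay} gives (\textit i), and continuity of $\theta$ gives (\textit{ii}). Let $b\in(b_c,10]$. Since $r(b_c)=0$, \eqref{eq:linear} shows that $\eta(b,m)=0$ for small $m$, that is, $\theta(b)>0$. Together with the case $b\ge10$ and ergodicity, this proves (\textit{iii}).

Finally, take $b=\frac12$ and let $d\to\infty$. The cluster of the origin converges in law to a Galton--Watson tree with Poisson offspring of mean $\frac12$ and one link on each edge. On such a tree, $\Lambda$ is the number of vertices, whatever the types of the links. Fatou's lemma and the bound $\E\Lambda\le2$ give $\E\Lambda\to2$. By \eqref{eq:gamma}, $b_c\to1$.
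\end{proof}

\begin{proof}[Proof of Theorem \ref{thrm:exponents}]
By \eqref{eq:poisson}, we have $\Lambda\le|\gamma|$, $\E|\gamma|\le1+b\,\E\Lambda$ and $\P(|\gamma|\ge n)\le\P(b\Lambda\ge n/4)+Ce^{-cn}$. So it suffices to treat $\Lambda$. The first statement is \eqref{eq:gamma}, together with $e^{-1/2}\le\E\Lambda\le2$ for $b\le\frac12$.

The function $\eta(b_c,\cdot)$ is positive, and both it and its derivative tend to zero as $m\downarrow0$. By \eqref{eq:inverse}, $\eta(b_c,m)\asymp m^2$. For $b\in(b_c,10]$ and $m<m_0$, \eqref{eq:linear} now shows that $\theta(b)\ge m$ if $b-b_c\ge Cm$, and that $\theta(b)<m$ if $b-b_c\le cm$. Since $\theta\ge\frac12$ for $b\ge10$, this proves the third statement.

It also follows that $M(b_c,\eta)\asymp\sqrt\eta$ for $\eta\le1$. Hence $\P_{b_c}(\Lambda\ge n)\le CM(b_c,1/n)\le Cn^{-1/2}$. For the lower bound, write
\[
c\sqrt\eta\le M(b_c,\eta)\le\eta\,\E[\min\{\Lambda,n\}]+\P(\Lambda\ge n)\le C\eta\sqrt n+\P(\Lambda\ge n),
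\]
and take $\eta$ to be a small multiple of $1/n$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{AN94} M. Aizenman and B. Nachtergaele. Geometric aspects of quantum spin states. \emph{Comm. Math. Phys.} 164, 1994.
\bibitem{AN84} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{Ang} O. Angel. Random infinite permutations and the cyclic time random walk. \emph{Discrete Math. Theor. Comput. Sci. Proc.} AC, 2003.
\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.
\bibitem{BELR} V. Betz, J. Ehlert, B. Lees and L. Roth. Sharp phase transition for random loop models on trees. arXiv:1812.03937.
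\bibitem{BKK} V. Betz, A. Klippel and M. N. Kraft. Loop percolation versus link percolation in the random loop model. arXiv:2408.00648.
\bibitem{BKLM} J. E. Bj\"ornberg, M. Kotowski, B. Lees and P. Mi{\l}o\'s. The interchange process with reversals on the complete graph. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{BU} J. E. Bj\"ornberg and D. Ueltschi. Critical parameter of random loop model on trees. arXiv:1608.08473.
\bibitem{BFF} A. Bovier, G. Felder and J. Fr\"ohlich. On the critical properties of the Edwards and the self-avoiding walk model of polymer chains. \emph{Nuclear Phys. B} 230, 1984.
\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.
\bibitem{ES} D. Elboim and A. Sly. Infinite cycles in the interchange process in five dimensions. arXiv:2211.17023.
\bibitem{Ham13} A. Hammond. Infinite cycles in the random stirring model on trees. \emph{Bull. Inst. Math. Acad. Sin.} 8, 2013.
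\bibitem{Ham15} A. Hammond. Sharp phase transition in the random stirring model on trees. \emph{Probab. Theory Related Fields} 161, 2015.
\bibitem{HH} A. Hammond and M. Hegde. Critical point for infinite cycles in a random loop model on trees. arXiv:1805.11772.
\bibitem{HS} T. Hara and G. Slade. On the upper critical dimension of lattice trees and lattice animals. \emph{J. Stat. Phys.} 59, 1990.
\bibitem{Har} T. E. Harris. Nearest-neighbor Markov interaction processes on multidimensional lattices. \emph{Adv. Math.} 9, 1972.
\bibitem{Kli} A. Klippel. Infinite cycles and the Poisson--Dirichlet law for random interchange. arXiv:2612.42698.
\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{Muh} P. M\"uhlbacher. Critical parameters for loop and Bernoulli percolation. arXiv:1908.10213.
\bibitem{OAI} OpenAI. Spontaneous magnetization in the quantum Heisenberg ferromagnet. Preprint, github.com/openai/math, 2026.
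\bibitem{Sch} O. Schramm. Compositions of random transpositions. \emph{Israel J. Math.} 147, 2005.
\bibitem{Sla} G. Slade. \emph{The Lace Expansion and its Applications}. Lecture Notes in Mathematics 1879, Springer, 2006.
\bibitem{Tot} B. T\'oth. Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet. \emph{Lett. Math. Phys.} 28, 1993.
\bibitem{Uel} D. Ueltschi. Random loop representations for quantum spin systems. \emph{J. Math. Phys.} 54, 2013.
\end{thebibliography}
\end{document}
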